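\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}
\begin{center}
{\Large\bf Complex KAM tori for smooth Hamiltonian systems\\[3pt]
with two degrees of freedom}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Consider a Hamiltonian with two degrees of freedom that is analytic in the momenta but only smooth in the angles, such as kinetic energy plus a smooth potential. We show that its KAM tori are boundary values of a holomorphic family. They therefore depend on the action monogenically, as Kolmogorov suggested for analytic systems. Near integrability, the actions of any set of KAM tori of positive measure determine those of the others. We also identify the singularities of the family. Each short gap between two KAM tori has a nonnegative residue, which vanishes exactly when the gap is filled with invariant graphs. These graphs are then smooth and depend analytically on the action.
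\end{abstract}

\section{Introduction}

The Lagrangean tori of KAM theory are indexed by a Cantor set, and they depend on the index smoothly in the sense of Whitney \cite{Po}. Broer, Cushman and Fass\`o \cite{BCF} used this, together with a partition of unity, to assemble them into a global bundle. Whitney smoothness is a flexible property. It does not relate distant tori, and the interpolation across a gap says nothing about the motion in that gap.

We show that in two degrees of freedom the family is far more rigid, even for systems that are not analytic. We keep the angles real and let only the momenta become complex. The Hamilton--Jacobi equation then becomes elliptic, and its solutions connect the KAM tori by passing around the gaps. A convex variational problem describes what happens inside the gaps.

\subsection{Motivation}

In 1954 Kolmogorov \cite{Ko} asked whether solutions of small divisor problems are monogenic functions of the frequency, in the sense of Borel. For analytic circle maps see Herman \cite{Her}. For invariant curves of analytic standard-like maps this was proved by Carminati, Marmi and Sauzin \cite{CMS}, who also obtain a natural boundary at real frequencies. Consequences for Mather's $\beta$-function, and an extension to analytic billiard-like maps, are in \cite{CMSS,FKT,Hel}. These works need analyticity in the angle, because a complex frequency moves the angle into the complex domain.

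Two questions arise. Does any such rigidity hold for a smooth potential or a smooth metric? And what do the singularities of the monogenic function say about the dynamics? Theorems 1 and 2 answer these questions. We know of no earlier quasi-analyticity result for KAM tori of $C^\infty$ potentials, and of no earlier criterion for removing the singularity over a given gap.\medskip

\noindent\textbf{Remark.} Several ingredients have precedents. Arnold's complex rotation number also makes sense for smooth circle maps, see \cite{BG}. Magnanini and Talenti \cite{MT} treated the planar complex eikonal equation by a convex functional. The link between complex Burgers and Monge--Amp\`ere equations is used in \cite{KO}. Our subharmonicity lemma is a nonlinear relative of Keller's duality \cite{Ke}, and the comparison of areas in the fibres and in cohomology goes back to Burago and Ivanov \cite{BI}. Integrability is characterized in \cite{Ma,Ba,MS} by differentiability of the minimal action \emph{at the resonances}, whereas our criterion uses only the KAM tori. For billiards, a continuous foliation near the boundary forces analyticity \cite{O}.

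\subsection{Formulation of the results}

Let $\av{\cdot}$ be the average over $\T^2=\R^2/\Z^2$. We identify one-forms with maps $\T^2\to\C^2$, so the cohomology class of a closed form $P$ is $\av P=(\av P_1,\av P_2)$. The products $p\cdot q$ and $p\wedge q=p_1q_2-p_2q_1$ are complex bilinear, and $J(p_1,p_2)=(-p_2,p_1)$. A vector field $\xi$ is divergence free exactly when $J\xi$ is closed. For closed $P,Q$ and divergence free $\xi$, all in $L^2$,
\begin{equation}\label{dc}
\av{P\wedge Q}=\av P\wedge\av Q,\qquad \av{P\cdot\xi}=\av P\cdot\av\xi .
\end{equation}

Let $H\in C^\infty(\T^2\times\R^2)$ and $\Sigma=\{H=0\}$. We assume throughout that each set $B_x=\{p\mid H(x,p)\le0\}$ is compact and convex, with $0$ in its interior. We also assume that its boundary $\Sigma_x$ has positive curvature and that $H_p\ne0$ there. The main example is $H=\frac12|p|^2+V(x)-e$ with $e>\max V$.

If $P$ is a real closed form with $H(x,P(x))=0$, its graph is an invariant Lagrangean torus with actions $\av P$. We speak of \emph{the torus $P$}. Let $K$ be the set of classes of real closed $L^\infty$ forms with $P(x)\in B_x$ almost everywhere. This convex body is a sublevel set of Mather's $\alpha$-function. For a geodesic flow it is the dual unit ball of the stable norm. The class of every continuous closed form with graph in $\Sigma$ lies on $\partial K$. We put
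\[
\alpha(y)=\max\{c_1\mid (c_1,y)\in K\}.
\]

Let $P_0$ be a smooth torus and $X_0=H_p(x,P_0)$. We call $P_0$ \emph{$M$-regular, with action} $y=\av{P_0}_2$, if the following two conditions hold.
\begin{itemize}
\item[(R1)] Each $B_x$ contains the disc $|p|\le1/M$. On $\Sigma_x$ the curvature lies in $[1/M,M]$ and $|H_p|\ge1/M$. The function $H$ extends smoothly to $\{(x,p)\in\T^2\times\C^2\mid |p-P_0(x)|<1/M\}$, holomorphically in $p$, with $C^4$ norm at most $M$.
\item[(R2)] There are smooth real closed forms $P_1,\dots,P_6$ with
\[
H\bigl(x,P_0+\delta P_1+\dots+\delta^6P_6\bigr)=O(\delta^7).
\]
Here $\av{P_1}_2=1$, $\av{P_j}_2=0$ for $j\ge2$, and $\|P_j\|_{C^2}\le M$ for $0\le j\le6$. Moreover $P_1=wJX_0$ for a function $w\ge1/M$.
\end{itemize}
If $H$ is analytic in $p$, every smooth Diophantine torus with positive first frequency is $M$-regular for some $M$, see section 2.7. The sign of that frequency can be reversed by $(x,p)\mapsto(-x,-p)$.

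\begin{description}
\item[Theorem 1.] {\sc (monogenic)} For every $M$ there are $\delta_0,C>0$ with the following property. Let $E\subseteq\R$ be a compact set with at least two points, whose bounded complementary intervals have length at most $\delta_0$. Suppose that each $y\in E$ is the action of an $M$-regular torus $P^y$. Put
\[
\mathcal E=\{z\in\C\mid \min E\le\re z\le\max E,\ \operatorname{dist}(\re z,E)\le|\im z|\le\delta_0\}.
\]
Then $y\mapsto P^y$ extends to a map $P$ from $\mathcal E$ to the closed complex forms of Sobolev class $W^{2,2}$, such that:
\begin{enumerate}
\item $H(x,P(z))=0$, $\av{P(z)}_2=z$ and $P(\bar z)=\overline{P(z)}$. The function $\alpha(z)=\av{P(z)}_1$ extends $\alpha|_E$.
\item $P$ is monogenic: there is a $C$-Lipschitz map $P'$ on $\mathcal E$ with
\[
\|P(z')-P(z)-P'(z)(z'-z)\|\le C|z'-z|^2\qquad(z,z'\in\mathcal E).
\]
\item $P$ is determined, among monogenic maps on $\mathcal E$, by its restriction to any subset of $E$ of positive measure. The same is true of $\alpha$.
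\end{enumerate}
\end{description}

Now take two $M$-regular tori with actions $y_-<y_+\le y_-+\delta_0$. The \emph{gap} $\mathcal G\subseteq\Sigma$ between them is the union of the counterclockwise arcs $\mathcal G_x\subseteq\Sigma_x$ from $P^{y_-}(x)$ to $P^{y_+}(x)$. Its contact volume is $\operatorname{vol}\mathcal G=\av{\int_{\mathcal G_x}p\wedge dp}$. We call $\mathcal G$ \emph{filled} if it is foliated by a continuous one-parameter family of graphs of continuous closed forms.

Let $\Gamma$ be the positively oriented boundary of the square with diagonal $[y_-,y_+]$. Let $\Gamma_+$ be its upper half, run from $y_-$ to $y_+$. Theorem 1 defines $P$ and $\alpha$ on $\Gamma$. The \emph{residue} of the gap is
\[
R=-\frac1{2\pi i}\oint_\Gamma z\,\alpha(z)\,dz=\frac1\pi\im\int_{\Gamma_+}z\,\alpha(z)\,dz .
\]

\begin{description}
\item[Theorem 2.] {\sc (gaps)} If $\delta_0=\delta_0(M)$ is small enough, then
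\[
R\ge0,\qquad \operatorname{vol}\mathcal G=\int_{\Gamma_+}(\alpha\,dz-z\,d\alpha),
\]
and the following are equivalent.
\begin{itemize}
\item[a)] $R=0$.
\item[b)] $\alpha|_\Gamma$ extends continuously to the closed square, holomorphically inside.
\item[c)] The gap is filled.
\item[d)] $P|_\Gamma$ extends in the same way, and the forms $P(y)$, $y_-<y<y_+$, are $C^\infty$ invariant tori which foliate the interior of the gap.
\end{itemize}
\end{description}

Neither theorem assumes near integrability. For the first corollary we do assume it. Let $h(p)$ satisfy our standing assumptions. Let $I$ be a compact interval in the interior of the projection of $\{h\le0\}$ to the second axis. Suppose that $h$ is holomorphic on a complex neighbourhood $N$ of the arc $\{(\alpha_h(y),y)\mid y\in I\}$. We consider $H=h+f$, where $f$ is smooth, is supported in a fixed compact set, and extends to $\T^2\times N$ holomorphically in $p$. Smallness refers to the $C^\infty$ topology, for $f$ and its extension.

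\begin{description}
\item[Corollary 1.] {\sc (unique continuation)} Let $\eta>0$ be small. For all sufficiently small $f$, theorems 1 and 2 apply to a compact set $E_f\subseteq I$ of actions of KAM tori, with $|I\setminus E_f|<\eta$. If $\alpha_{h+f}=\alpha_{h+g}$ on a subset of $E_f\cap E_g$ of positive measure, then they agree on all of $E_f\cap E_g$. In that case corresponding gaps of this set have the same volume, and each is filled for both systems or for neither.

\item[Corollary 2.] {\sc (dichotomy)} Let $H$ extend smoothly, and holomorphically in $p$, to a neighbourhood of $\Sigma$ in $\T^2\times\C^2$. Consider tori with positive first frequency.
\begin{enumerate}
\item If such tori smoothly foliate an open part of $\Sigma$, then they depend real analytically on $y$, and so does $\alpha$.
\item Suppose that $\alpha$ agrees with a real analytic function on a set of positive measure consisting of actions of smooth Diophantine tori. Then an open part of $\Sigma$ is smoothly foliated by invariant tori.
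\end{enumerate}
\end{description}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item Analyticity in the momenta cannot be dropped. For $H=h(p)$ the curve $\partial K$ can be any smooth curve of positive curvature around $0$.
\item Suppose that no open part of $\Sigma$ is foliated by invariant graphs. By theorem 2, $\alpha$ then has no holomorphic continuation to a neighbourhood of any non-isolated point of $E$.
\item Analyticity is needed only near the tori, and a short arc of nonzero curvature can be completed to a smooth convex curve. So the results apply in the action angle charts of \cite{BCF}, for two degrees of freedom, wherever the system is isoenergetically nondegenerate.
\item We make no claim for three or more degrees of freedom, where the complex Hamilton--Jacobi equation is not elliptic.
\end{enumerate}

\section{Proof}

We first attach a cone of complex solutions to each regular torus and show that the cones fit together. We then continue $\im\int\alpha\,dz$ into each gap as a subharmonic function. Unless stated otherwise, the constants $c,C$ and those implied by $O(\cdot)$ depend only on $M$.

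\subsection{The linearized equation}

Let $\mathcal Q$ be the space of closed complex $W^{2,2}$ forms $Q$ with $\av Q_2=0$.

\begin{description}
\item[Lemma 1.] {\sc (ellipticity)} Let $X:\T^2\to\C^2$ be continuous, with $c\le|X|\le C$ and $\re X\wedge\im X\ge\tau$, where $0<\tau\le1$. Then
\[
\|Q\|_{L^2}\le C\tau^{-1}\|X\cdot Q\|_{L^2}
\]
for every closed $Q\in L^2$ with $\av Q_2=0$. If $X$ is smooth and $\|X\|_{C^2}\le C$, then $Q\mapsto X\cdot Q$ is an isomorphism $\mathcal Q\to W^{2,2}$, whose inverse has norm at most $C\tau^{-3}$.
\end{description}
\textbf{Proof.} Write $Q=qJX+S$ with $S=(X\cdot Q)\bar X/|X|^2$. Then
\[
\re Q\wedge\im Q=|q|^2\,\re X\wedge\im X+O(|q||S|+|S|^2).
\]
The classes of $\re Q$ and $\im Q$ are parallel, so the left side has average zero by (\ref{dc}). Hence $\|q\|_{L^2}\le C\tau^{-1}\|S\|_{L^2}$, which is the first claim.

The derivatives of $Q$ are closed and have average zero. Applying the first claim to the first and second derivatives gives $\|Q\|_{W^{2,2}}\le C\tau^{-3}\|X\cdot Q\|_{W^{2,2}}$.

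The operator $X\cdot\nabla:W^{3,2}\to W^{2,2}$ is elliptic. Its transpose has the same principal part up to sign, so its index is zero. Since $\mathcal Q=\C\,dx_1\oplus dW^{3,2}$, our operator also has index zero. Being injective, it is onto. \eop

\subsection{Complex tori near a real torus}

Fix an $M$-regular torus $P_0$ with action $y$. Let $\mathcal U_x$ be the convex set of all $p\in\C^2$ such that $|p-P_0(x)|<\varepsilon$, and $\im p$ is nonzero and makes an angle less than $\varepsilon$ with $JX_0(x)$. On $\mathcal U_x$ we have
\[
\re H_p=X_0+O(\varepsilon),\qquad \im H_p=|\im p|\,(v+O(\varepsilon)),
\]
where $v=H_{pp}(x,P_0)JX_0/|X_0|$. The number $X_0\wedge v$ is $|X_0|^2$ times the curvature of $\Sigma_x$, so it is at least $M^{-3}$. We can therefore fix $\varepsilon$ such that
\begin{equation}\label{ell}
\re X\wedge\im X\ge c\tau
\end{equation}
whenever $X$ is an average of values of $H_p$ at points of $\mathcal U_x$ with $|\im p|\ge\tau$.

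For small $\rho_0=\rho_0(M)$ put $\Delta=\{\delta\in\C\mid|\delta|<\rho_0,\ |\delta|<3\im\delta\}$, and let $\widetilde P(\delta)=\sum_{j=0}^6\delta^jP_j$.

\begin{description}
\item[Lemma 2.] {\sc (cone)} For each $z$ there is at most one closed $W^{2,2}$ form $P$ with
\[
P(x)\in\mathcal U_x,\qquad H(x,P)=0,\qquad\av P_2=z .
\]
For $z=y+\delta$ with $\delta\in\Delta$ this form exists, depends holomorphically on $z$, and satisfies $\|P-\widetilde P(\delta)\|_{W^{2,2}}\le C|\delta|^4$.
\end{description}
\textbf{Proof.} Two solutions $P,P^*$ satisfy $X\cdot(P-P^*)=0$, where $X$ is the average of $H_p$ over the segment joining them. By (\ref{ell}) and lemma 1 they coincide.

For $\delta\in\Delta$ we have $\im\widetilde P=(\im\delta)\,wJX_0+O(|\delta|^2)$. So $\widetilde P$ takes its values in $\mathcal U_x$, and lemma 1 applies to $X=H_p(x,\widetilde P)$ with $\tau=c|\delta|$. For $Q\in\mathcal Q$ write
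\[
H(x,\widetilde P+Q)=H(x,\widetilde P)+X\cdot Q+\mathcal N(Q).
\]
The $C^2$-valued function $\delta\mapsto H(x,\widetilde P(\delta))$ is bounded and holomorphic on a disc of radius $c$, and has a zero of order $7$. Its norm is therefore at most $C|\delta|^7$. Since $W^{2,2}$ is a Banach algebra, Cauchy's estimates in $p$ give
\[
\|\mathcal N(Q)-\mathcal N(Q^*)\|\le C(\|Q\|+\|Q^*\|)\|Q-Q^*\|
\]
for small $Q,Q^*$. Consider the map
\[
Q\mapsto-(X\cdot)^{-1}\bigl(H(x,\widetilde P)+\mathcal N(Q)\bigr).
\]
It preserves a ball of radius $C|\delta|^4$ and has Lipschitz constant $O(|\delta|)$ there. Its iterates starting at $0$ are holomorphic in $\delta$ and converge uniformly. The limit $Q$ gives the solution $P=\widetilde P+Q$, which still takes values in $\mathcal U_x$. \eop

\subsection{Glueing}

The field $wX_0=-JP_1$ is divergence free, with average $\nu=(1,-\av{P_1}_1)$. The curvature bound gives $X_0\cdot(P_0-p)\ge c|p-P_0|^2$ for $p\in B_x$. Multiply by $w$ and use (\ref{dc}). For every real closed form $P^*$ with values in $B_x$ we obtain
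\begin{equation}\label{real}
c\,\av{|P^*-P_0|^2}\le\nu\cdot(\av{P_0}-\av{P^*}).
\end{equation}
Thus $\av{P_0}=(\alpha(y),y)$, and $y$ determines $P_0$.

Adding the inequalities (\ref{real}) for two $M$-regular tori gives $\|P^y-P^{y'}\|_{L^2}^2\le C|y-y'|$. Both forms are $C$-Lipschitz, so
\begin{equation}\label{close}
\|P^y-P^{y'}\|_{C^0}\le C|y-y'|^{1/4}.
\end{equation}

\noindent\textbf{Proof of theorem 1.} If the cones $y+\Delta$ and $y'+\Delta$ meet, then $|y-y'|<2\rho_0$. For small $\rho_0$, (\ref{close}) shows that the solutions attached to $y'$ take values in the sets $\mathcal U_x$ of $y$. By lemma 2 the two families agree on the overlap. This defines $P$ on $E+\Delta$. We define it on the mirror image by conjugation. For $\delta_0\le\rho_0/3$ these sets cover $\mathcal E\setminus E$, and item 1 follows.

On the narrower cones $|\re z-y|\le|\im z|\le\delta_0$, lemma 2 and Cauchy's estimates give $\|P''\|\le C$. They also give $P\to P_0$ and $P'\to P_1$ at the vertex. We set $P'(y)=P_1$.

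Any two points $z,z'\in\mathcal E$ are joined in $\mathcal E$ by a polygon of length at most $C|z-z'|$, which meets $\R$ at finitely many points and approaches each of them within its narrow cone. Indeed, within one half plane we move vertically away from $\R$, then horizontally, then back. To change half planes we first go to the point of $E$ nearest to $\re z$. Integrating $P''$ along such a polygon proves item 2.

The parts of the interior of $\mathcal E$ above and below $\R$ are Jordan domains with rectifiable boundaries containing $E$. By the Riesz--Privalov theorem \cite{Pom}, a function that is holomorphic in such a domain, continuous on its closure, and zero on a boundary set of positive length vanishes identically. Applied to linear functionals of a difference, this proves item 3. \eop

\subsection{A convex integrand}

In sections 2.4--2.6 we take $P_0=P^{y_-}$. Let $\ell(x,\xi)=\max_{p\in B_x}p\cdot\xi$.

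\begin{description}
\item[Lemma 3.] {\sc (Monge--Amp\`ere)} There is a continuous function $L(x,\xi)$ on $\T^2\times\R^2$, convex in $\xi$, with the following properties.
\begin{enumerate}
\item $\ell\le L\le\ell+C|\xi|^2$. For large $|\xi|$ we have $L=\ell+b'(|\xi|-s_0)^2$, with constants $b',s_0>0$.
\item $\det D_\xi^2L\ge1$ almost everywhere.
\item Let $a,\xi\in\R^2$ satisfy $|a-P_0(x)|<c$, $|\xi|<c$ and $\xi\cdot X_0(x)>0$. If $H(x,a+iJ\xi)=0$, then $a=\nabla_\xi L(x,\xi)$.
\end{enumerate}
\end{description}
\textbf{Proof.} We suppress $x$, on which the construction depends continuously. Let $\gamma(\varphi)\in\Sigma_x$ be the point with outer normal $\mathbf e(\varphi)=(\cos\varphi,\sin\varphi)$. Then $\gamma'=rJ\mathbf e$, where $r\ge1/M$ is the radius of curvature. Let $\gamma(\varphi_0)=P_0$. By (R1), $\gamma$ extends holomorphically to a disc of fixed size about $\varphi_0$, and parametrizes the complex curve $\{H=0\}$ near $P_0$. Write
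\[
\gamma(\sigma+i\rho)=a+iJ\xi,\qquad a=\gamma(\sigma)+O(\rho^2),\quad \xi=\rho\,r(\sigma)\mathbf e(\sigma)+O(\rho^3).
\]
In polar coordinates $\xi=s\,\mathbf e(\theta)$, the map $(\sigma,\rho)\mapsto(\theta,s)$ is a diffeomorphism near $(\varphi_0,0)$, with $\theta=\sigma+O(\rho^2)$. So $a$ is a function of $\xi$ on a small sector $|\theta-\varphi_0|<4\kappa$, $0<s<\kappa$.

On a complex curve the form $dp_1\wedge dp_2$ vanishes. Its imaginary and real parts give
\[
da_1\wedge d\xi_1+da_2\wedge d\xi_2=0,\qquad da_1\wedge da_2=d\xi_1\wedge d\xi_2 .
\]
Hence $a=\nabla L_0$ on the sector, with $\det D^2L_0=1$. We normalize $L_0$ to vanish at the vertex. Since $\partial_sL_0=\gamma(\theta)\cdot\mathbf e(\theta)+O(s^2)$, we have $L_0=\ell+s^3m(s,\theta)$, with $m$ smooth up to $s=0$.

For any $C^2$ function $\tilde m$, the Hessian of $\ell+s^3\tilde m$ in the polar frame is
\begin{equation}\label{hess}
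\begin{pmatrix}6s\tilde m+O(s^2)&O(s)\\O(s)&r/s+O(s)\end{pmatrix}.
\end{equation}
In particular $D^2L_0$ is positive definite for small $s$.

It remains to extend $L_0$. Let $n_\pm$ be the outer normals of the two sides of the angle $|\theta-\varphi_0|\le\kappa$. The function $\psi=(\xi\cdot n_+)_+^3+(\xi\cdot n_-)_+^3$ is convex and $C^2$, and vanishes exactly on this angle. Put
\[
L=\ell+\chi_1(s)\bigl(\chi_2(\theta)s^3m+b\psi\bigr)+b'(s-s_0)_+^2 .
\]
The cutoff $\chi_1$ is $1$ for $s\le2s_0$ and $0$ for $s\ge3s_0$. The cutoff $\chi_2$ is $1$ for $|\theta-\varphi_0|\le2\kappa$ and $0$ for $|\theta-\varphi_0|\ge3\kappa$. We check three regions.
\begin{itemize}
\item Where $s\le2s_0$ and $|\theta-\varphi_0|\le2\kappa$, we have $D^2L\ge D^2L_0$.
\item Choose $b$ so that $\tilde m=\chi_2m+b\psi(\mathbf e(\theta))\ge M$ for $|\theta-\varphi_0|\ge2\kappa$. There (\ref{hess}) has determinant $6r\tilde m+O(s)$. So it is positive definite with determinant at least $1$ for $s\le2s_0$, once $s_0$ is small.
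\item For $s\ge2s_0$ the last term has Hessian at least $b'$, and the other terms have bounded Hessian. We take $b'$ so large that $D^2L\ge1$ there.
\end{itemize}
Thus $L$ is locally $C^{1,1}$ and locally convex away from $0$, and by continuity it is convex on $\R^2$. Its tangent cone at $0$ is $\ell$, so $L\ge\ell$. Finally $L=L_0$ for $s<s_0$ and $|\theta-\varphi_0|<\kappa$, which gives item 3. \eop

\subsection{A subharmonic function}

For $t>0$ define
\[
U(y+it)=\inf\bigl\{\av{L(x,\xi)-y\xi_2}\ \big|\ \xi\in L^2,\ \operatorname{div}\xi=0,\ \av{\xi_1}=t\bigr\}.
\]
This function is finite, convex in $t$ and concave in $y$. Hence it is locally Lipschitz.

\begin{description}
\item[Lemma 4.] {\sc (potential)}
\begin{enumerate}
\item $U$ is subharmonic.
\item For $y\in[y_-,y_+]$ we have $U=O(t)$, and $U/t\to\alpha(y)$ as $t\downarrow0$.
\item $dU=\im(\alpha(z)\,dz)$ near $\Gamma_+\setminus\{y_\pm\}$, provided $\delta_0$ is small.
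\end{enumerate}
\end{description}
\textbf{Proof.} 1. Mollify $L$ in $(x,\xi)$. The inequality $\det D^2_\xi L\ge1$ is preserved, because $\sqrt{\det}$ is concave and increasing on positive matrices. The mollified Hessian is bounded, hence also uniformly positive. As the mollifier shrinks, the integrand changes by $o(1)(1+|\xi|^2)$, so the corresponding functions $U$ converge locally uniformly. It therefore suffices to treat a mollified integrand.

For such an integrand the minimizer $\xi$ is unique. Its stream function solves a uniformly elliptic scalar equation. By standard regularity theory and the implicit function theorem, $\xi$ is smooth in $(x,y,t)$. The Euler--Lagrange equation says that $a=\nabla_\xi L(x,\xi)$ is closed, with $\av{a_2}=y$. Moreover $U_y=-\av{\xi_2}$ and $U_t=\av{a_1}$.

Let $A=D^2_\xi L(x,\xi)$, $u=\partial_y\xi$ and $v=\partial_t\xi$. The fields $u,v$ are divergence free and the forms $Au,Av$ are closed. Their averages are
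\[
\av u=(0,-U_{yy}),\quad\av v=(1,*),\quad\av{Au}=(*,1),\quad\av{Av}=(U_{tt},0).
\]
By (\ref{dc}),
\[
\av{u\cdot Au}=\av{v\wedge u}=-U_{yy},\qquad\av{v\cdot Av}=U_{tt}.
\]
Since $\det A\ge1$, we have $2\,v\wedge u\le u\cdot Au+v\cdot Av$ at each point. Averaging gives $U_{yy}+U_{tt}\ge0$.

2. Let $N_y$ be the infimum of $\av{\ell(x,\xi)-y\xi_2}$ over divergence free $\xi$ with $\av{\xi_1}=1$. Item 1 of lemma 3 gives $tN_y\le U\le Ct$ for $t\le1$, and $U/t\to N_y$.

By the Hahn--Banach theorem, a class $k$ lies in $K$ exactly when $k\cdot\av\xi\le\av{\ell(x,\xi)}$ for all divergence free $\xi$. Hence $\alpha(y)\le N_y$. The class $(N_y,y)$ satisfies this condition. For $\av{\xi_1}>0$ this is the definition of $N_y$. For $\av{\xi_1}\le0$ it follows by comparison with $(\alpha(y),y)$. So $N_y=\alpha(y)$.

3. For $z=y+it$ near $\Gamma_+\setminus\{y_\pm\}$ write $P(z)=a+iJ\xi$. Then $a$ is closed, $\xi$ is divergence free, and
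\[
\av{a_2}=y,\qquad\av{\xi_1}=t,\qquad\alpha(z)=\av{a_1}-i\av{\xi_2}.
\]
For small $\delta_0$, lemma 3 gives $a=\nabla_\xi L(x,\xi)$. By convexity and (\ref{dc}), every divergence free $\xi^*$ satisfies
\[
\av{L(x,\xi^*)-y\xi_2^*}\ge\av{L(x,\xi)-y\xi_2}+\av{a_1}(\av{\xi_1^*}-t).
\]
So $\xi$ is a minimizer, $\re\alpha(z)$ is a subgradient of $U$ in $t$, and $\im\alpha(z)$ is a supergradient in $y$. Both are continuous in $z$, so they are the partial derivatives. \eop

Let $D$ be the open triangle bounded by $\Gamma_+$ and $[y_-,y_+]$. Let $\mu\ge0$ be the distributional Laplacian of $U$. We claim that
\begin{equation}\label{green}
\mu(D)=\re\int_{\Gamma_+}\alpha(z)\,dz-\int_{y_-}^{y_+}\alpha(y)\,dy,
\qquad\int_Dt\,d\mu=\pi R .
\end{equation}
Green's formula holds on $D\cap\{t>t_0\}$ for almost every $t_0$, as one sees by mollifying $U$. On $\Gamma_+$ the outward flux of $\nabla U$ is $\re(\alpha\,dz)$. On the base, $U_t$ decreases boundedly to $\alpha(y)$ as $t_0\downarrow0$, by convexity and item 2. This gives the first formula.

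With the harmonic weight $t$, the base contributes $O(t_0)$. In the limit the rest of the boundary contributes
\[
\int_{\Gamma_+}\bigl(t\re(\alpha\,dz)-U\,dy\bigr)=\int_{\Gamma_+}\bigl(t\re(\alpha\,dz)+y\,dU\bigr)=\im\int_{\Gamma_+}z\alpha\,dz,
\]
because $U$ vanishes at $y_\pm$. This gives the second formula. In particular $R\ge0$.

\subsection{Filling a gap}

We take $\delta_0$ so small that everything above also holds with $2M$ in place of $M$.\medskip

\noindent\textbf{Proof of theorem 2.} The function
\[
\zeta(x,p)=JX_0(x)\cdot(p-P_0(x))
\]
is a holomorphic coordinate on the complex curve $\{H(x,\cdot)=0\}$ near $P_0(x)$, ranging over a disc of fixed radius. On $\Sigma_x$ it is real and increases counterclockwise.

By item 2 of theorem 1, all difference quotients of $z\mapsto\zeta(x,P(z)(x))$ on $\Gamma$ equal $w|X_0|^2+O(\delta_0)$. So this map sends $\Gamma$ onto a positively oriented, piecewise $C^1$ Jordan curve $\Gamma_x$, and has a Lipschitz inverse $Z_x$. The curve is symmetric about $\R$. It meets $\R$ at $0$ and at $\zeta_+(x)=\zeta(x,P^{y_+}(x))>0$, and lies in the strip $0\le\re\zeta\le\zeta_+$. The arc $\mathcal G_x$ corresponds to $[0,\zeta_+]$ and has length $O(\delta_0)$.\smallskip

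\emph{The volume.} The form $p\wedge dp$ is holomorphic on the coordinate disc. By Cauchy's theorem, $\int_{\mathcal G_x}p\wedge dp=\int_{\Gamma_+}P\wedge P'\,dz$ for every $x$. Averaging with (\ref{dc}) gives the formula for $\operatorname{vol}\mathcal G$.\smallskip

The implications d) $\Rightarrow$ b) $\Rightarrow$ a) and d) $\Rightarrow$ c) are clear. Two implications remain.\smallskip

\emph{c) $\Rightarrow$ a).} Let $Q_s$, $0\le s\le1$, be the foliating family. For each $x$ the point $Q_s(x)$ runs monotonically through $\mathcal G_x$. So $k(s)=\av{Q_s}$ is a path in $\partial K$ of length $O(\delta_0)$. The arc $(\alpha(y),y)$, $y_-\le y\le y_+$, has the same end points. By (\ref{real}) and concavity its slope is at most $M$ in modulus, so it too has length $O(\delta_0)$. Since $K$ contains the disc of radius $1/M$, the two paths are homotopic in $\partial K$.

By (\ref{dc}), a Riemann sum $\sum Q_{s_j}\wedge Q_{s_{j+1}}$ has average $\sum k(s_j)\wedge k(s_{j+1})$. Passing to the limit gives
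\[
\operatorname{vol}\mathcal G=\int k\wedge dk=\int_{y_-}^{y_+}(\alpha\,dy-y\,d\alpha).
\]
Compare the two volume formulas and integrate by parts. The boundary terms agree, so $\int_{\Gamma_+}\alpha\,dz=\int_{y_-}^{y_+}\alpha\,dy$. By (\ref{green}), $\mu(D)=0$ and hence $R=0$.\smallskip

\emph{a) $\Rightarrow$ d).} The idea is that $H$ minimizes the residue, so that the first variation of the residue vanishes. For $j\ge0$ and a smooth real function $g$ put
\[
H_s=H+sW,\qquad W=g(x)\,\zeta^j\,\Pi,\qquad\Pi=\zeta^7(\zeta-\zeta_+(x))^7,
\]
with $W$ cut off for large real $p$. For small real $s$ both tori are $2M$-regular for $H_s$, with the same forms $P_0,\dots,P_6$. Hence $R(s)\ge0=R(0)$.

The iteration in lemma 2 also works for small complex $s$, because $X$ changes only by $O(|\delta|^6)$. So the solution is holomorphic in $s$ and bounded, uniformly on $\Gamma_+$. We may therefore differentiate $R$ under the integral sign, and $\dot R=0$, where a dot denotes $\partial_s$ at $s=0$.

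Let $X=H_p(x,P(z))$. Then $X\cdot\dot P=-W$ and $X\cdot P'=0$, so $P'=\omega JX$ for a function $\omega(x,z)$. The classes of $\dot P$ and $P'$ are $(\dot\alpha,0)$ and $(\alpha',1)$. Therefore
\[
\dot\alpha=\av{\dot P\wedge P'}=\av{\omega\,X\cdot\dot P}=-\av{\omega\,W(x,P)} .
\]
For fixed $x$ we have $\omega\,dz=d\zeta/(X_0\cdot X)$, and $X_0\cdot X$ is a nonvanishing holomorphic function of $\zeta$. Since $g$ is arbitrary, $\dot R=0$ yields
\[
\oint_{\Gamma_x}Z_x(\zeta)\,\Pi\,\zeta^j\,\frac{d\zeta}{X_0\cdot X}=0\qquad(x\in\T^2,\ j\ge0).
\]
By Runge's theorem, $\oint_{\Gamma_x}Z_x\Pi F\,d\zeta=0$ for every $F$ holomorphic near the closed region bounded by $\Gamma_x$. Take
\[
F=\zeta^j(\zeta+\eta)^{-7}(\zeta-\zeta_+-\eta)^{-7},\qquad\eta>0 .
\]
In the strip containing $\Gamma_x$ we have $|\Pi F|\le|\zeta|^j$. Letting $\eta\downarrow0$ we find $\oint_{\Gamma_x}Z_x\zeta^j\,d\zeta=0$ for all $j\ge0$.

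So the Cauchy integral of $Z_x$ vanishes outside $\Gamma_x$. By the jump formula, it extends $Z_x$ holomorphically to the inside. By the argument principle this extension is a conformal map onto the open square. It commutes with conjugation. Composing its inverse with the parametrization by $\zeta$ extends $z\mapsto P(z)(x)$ to the square, with $H=0$. As $y$ runs through $(y_-,y_+)$, the point $P(y)(x)$ runs diffeomorphically through the interior of $\mathcal G_x$.

For each $x$ the extension is the Cauchy integral of its values on $\Gamma$, and also their Poisson integral. Hence $P(z)$ is a closed $W^{2,2}$ form, holomorphic in $z$ and continuous up to $\Gamma$.

It remains to prove smoothness in $x$. On a small disc just below $\Gamma_+$ the extension agrees with the solution of lemma 2. There the $m$-th component $p_m$ of $P$ solves the elliptic equation $H_p(x,P)\cdot\nabla p_m=-H_{x_m}(x,P)$. Schauder estimates bound all its derivatives. So the Fourier coefficients $\widehat P_k(z)$ are bounded on the square, and are $O(|k|^{-n})$ for every $n$ on a disc. By the two constants theorem they decay faster than any power of $|k|$, locally uniformly in the open square. This proves d). \eop

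\subsection{Application of the KAM theorem}

A smooth torus $P_0$ is \emph{Diophantine} if there are a smooth diffeomorphism $\Theta$ of $\T^2$ homotopic to the identity, a smooth function $\lambda>0$ and a Diophantine vector $\Omega$ such that $D\Theta\,X_0=\lambda\Omega$. Assume $\Omega_1>0$.

Such a torus satisfies (R2). Indeed, for $Q=\Theta^*(k+dv)$ with constant $k$, the equation $X_0\cdot Q=g$ reads
\[
\Omega\cdot k+\Omega\cdot\nabla v=(g/\lambda)\circ\Theta^{-1}.
\]
For smooth $g$ and prescribed $k_2$, it has a unique smooth solution $Q$. Taking $g=0$ and $k_2=1$ gives $P_1=wJX_0$, with $w=\det D\Theta/(\lambda\Omega_1)>0$. Each later $P_j$ solves this equation with $k_2=0$ and a right side determined by $P_0,\dots,P_{j-1}$.\medskip

\noindent\textbf{Proof of corollary 1.} We use the smooth isoenergetic KAM theorem \cite{Po,BH} in the following form. Given $\eta>0$, there are Diophantine constants such that, for all small $f$, the level $\Sigma$ contains Diophantine tori with these constants whose actions form a compact set $E_f\subseteq I$ with $|I\setminus E_f|<\eta$. As $f\to0$, the data $P_0,\Theta,\lambda$ approach their unperturbed values in $C^\infty$, uniformly on $E_f$.

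With the Diophantine constants fixed, the forms $P_j$ then approach the Taylor coefficients of $y\mapsto(\alpha_h(y),y)$, uniformly on $E_f$. So for small $f$ all these tori are $M$-regular, with $M$ depending only on $h$, $I$ and $N$.

Take $\eta<\delta_0/2$. Then the gaps of $E_f$ and of $E_f\cap E_g$ are shorter than $\delta_0$. Under the hypothesis of the corollary, theorem 1 shows that the two functions $\alpha$ agree on the set $\mathcal E$ built from $E_f\cap E_g$. The statements about gaps follow from theorem 2. \eop

\noindent\textbf{Proof of corollary 2.} Here (R1) holds for all tori once $M$ is large.

1. Parametrize the leaves counterclockwise by $s$. Then $\partial_sP=\tilde wJX_0$ with $\tilde w>0$, and $\tilde w\,dx$ is an invariant measure on the leaf. So $dy/ds=\av{\tilde wX_0}_1>0$. Taylor expansion in $y$ gives (R2), locally uniformly. Apply theorem 1 with $E$ an interval. Then $\mathcal E$ is a rectangle and $P$ is holomorphic inside it.

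2. The set of actions of $M$-regular tori is a continuous image of a Borel set in a Polish space, so it is measurable. Hence for some $M$ there is a compact set $E$ of such actions, of positive measure, on which $\alpha$ equals the given analytic function $F$. We may assume that its diameter $d$ is less than $\delta_0$, and that $F$ is holomorphic on the $2d$-neighbourhood of $E$. The Riesz--Privalov theorem gives $\alpha=F$ on $\mathcal E\cap\{|\im z|\le d\}$. So condition b) of theorem 2 holds for $y_-=\min E$ and $y_+=\max E$, and d) follows. \eop

\section{An application}

Consider a particle in a smooth periodic potential $V$ at a high energy $e$. After scaling the momenta, the energy level is
\[
|p|^2=n(x)^2,\qquad n^2=1-V/e .
\]
This is also the geodesic flow of the metric $n^2|dx|^2$, whose area is $\av{n^2}$. Fix a compact interval $I\subseteq(-1,1)$. For $n$ close to $1$, corollary 1 provides a set $E\subseteq I$ of KAM actions and a constant $\delta_0$. In this example the complex tori can be followed all the way to infinity.

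\begin{description}
\item[Theorem 3.] {\sc (area)} Let $n$ be sufficiently close to $1$ in $C^\infty$. Then $\alpha$ continues holomorphically to the half plane $\im z>\delta_0/2$, where
\[
\alpha(z)^2+z^2\to\av{n^2}\qquad(z\to\infty).
\]
Hence the values of $\alpha$ on any subset of $E$ of positive measure determine the area. If the corresponding points $(\alpha(y),y)$ lie on an ellipse centred at $0$, then $n$ is constant.
\end{description}
\textbf{Proof.} For $P=(p_1,p_2)$ put $A=p_1-ip_2$ and $B=p_1+ip_2$. The Hamilton--Jacobi equation is $AB=n^2$. The form $P$ is closed exactly when $A=\lambda+\mathcal BB$ for a constant $\lambda$. Here $\mathcal B$ is the Fourier multiplier $(k_1-ik_2)/(k_1+ik_2)$, set equal to $0$ at $k=0$. So with $q=A-\lambda$ we have to solve
\[
q=\mathcal B\Bigl(\frac{n^2}{\lambda+q}\Bigr).
\]
The operator $\mathcal B$ has norm $1$ on $W^{2,2}$. At $n=1$ and $q=0$ the right side vanishes and has derivative $-\lambda^{-2}\mathcal B$. Fix $\epsilon>0$. For $n$ close to $1$ the right side is a contraction of a small ball, uniformly for $|\lambda|>1+\epsilon$. The fixed point is holomorphic in $\lambda$, and is $O(\|n^2-1\|/|\lambda|)$ with a constant depending on $\epsilon$. The class of the solution is
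\[
\av P_1=\tfrac12(\lambda+\av B),\qquad z=\tfrac1{2i}(\av B-\lambda).
\]

For $n=1$ we have $z=(\lambda^{-1}-\lambda)/2i$, which maps $|\lambda|>1$ conformally onto $\C\setminus[-1,1]$. Choose $\epsilon$ so that the preimage of our half plane lies in $|\lambda|>1+2\epsilon$. By Rouch\'e's theorem, for $n$ close to $1$ the map $\lambda\mapsto z$ has a holomorphic inverse on the half plane, close to the unperturbed one.

Now let $z\in\mathcal E$ with $\im z>\delta_0/2$. The solution just found is close to the constant form $(\sqrt{1-z^2},z)$. So it takes its values in the sets $\mathcal U_x$ of the nearest KAM torus, and by lemma 2 it equals $P(z)$. This gives the continuation of $\alpha$. Moreover
\[
\alpha^2+z^2=\lambda\av B=\Bigl\langle\frac{n^2\lambda}{\lambda+q}\Bigr\rangle\to\av{n^2},\qquad\frac\alpha z\to-i .
\]
Item 3 of theorem 1 now shows that the area is determined as claimed.

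Finally let $S$ be a real quadratic form with $S(\alpha(y),y)=1$ on a subset of $E$ of positive measure. By the Riesz--Privalov theorem this identity holds on $\mathcal E$, and hence on the half plane. Letting $z\to\infty$ gives $S(-i,1)=0$, so $S$ is a multiple of the Euclidean form. Therefore $\alpha^2+z^2$ is constant, equal to $\av{n^2}$. For a real torus $P^y$ this says that $|\av{P^y}|^2=\av{|P^y|^2}$. So $P^y$ is constant, and so is $n=|P^y|$. \eop

\noindent\textbf{Remark.} The set of tori in theorem 3 may lie in an arbitrarily narrow cone of directions, on a single energy level. By corollary 1 the same data determine the volume of every other gap of $E$, and decide whether it is filled.

\begin{thebibliography}{99}
\bibitem{Ba} V. Bangert, Geodesic rays, Busemann functions and monotone twist maps, \emph{Calc. Var.} 2 (1994).
\bibitem{BCF} H. Broer, R. Cushman and F. Fass\`o, Geometry of KAM tori for nearly integrable Hamiltonian systems, arXiv preprint, 2002.
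\bibitem{BH} H. Broer and G. Huitema, A proof of the isoenergetic KAM-theorem from the ``ordinary'' one, \emph{J. Differential Equations} 90 (1991).
\bibitem{BG} X. Buff and N. Goncharuk, Complex rotation numbers, \emph{J. Mod. Dyn.} 9 (2015).
\bibitem{BI} D. Burago and S. Ivanov, On asymptotic volume of Finsler tori, minimal surfaces in normed spaces, and symplectic filling volume, \emph{Ann. of Math.} 156 (2002).
\bibitem{CMS} C. Carminati, S. Marmi and D. Sauzin, There is only one KAM curve, \emph{Nonlinearity} 27 (2014).
\bibitem{CMSS} C. Carminati, S. Marmi, D. Sauzin and A. Sorrentino, On the regularity of Mather's $\beta$-function for standard-like twist maps, arXiv:2003.01402.
\bibitem{FKT} C. Fierobe, V. Kaloshin and F. Trujillo, Rigidity of Mather's $\beta$-function on a KAM set for analytic billiards-like maps and unique quasi-analytic continuation, arXiv:2608.15401.
\bibitem{Hel} M. Helfter, Jet rigidity of Mather's $\beta$-function and complexified KAM curves holomorphic in potential for analytic standard maps, arXiv:2609.15617.
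\bibitem{Her} M. Herman, Simple proofs of local conjugacy theorems for diffeomorphisms of the circle with almost every rotation number, \emph{Bol. Soc. Brasil. Mat.} 16 (1985).
\bibitem{Ke} J. Keller, A theorem on the conductivity of a composite medium, \emph{J. Math. Phys.} 5 (1964).
\bibitem{KO} R. Kenyon and A. Okounkov, Limit shapes and the complex Burgers equation, \emph{Acta Math.} 199 (2007).
\bibitem{Ko} A. Kolmogorov, The general theory of dynamical systems and classical mechanics, \emph{Proc. ICM Amsterdam}, 1954.
\bibitem{MT} R. Magnanini and G. Talenti, On complex-valued solutions to a 2D eikonal equation. Part one: qualitative properties, \emph{Contemp. Math.} 238 (1999).
\bibitem{MS} D. Massart and A. Sorrentino, Differentiability of Mather's average action and integrability on closed surfaces, \emph{Nonlinearity} 24 (2011).
\bibitem{Ma} J. Mather, Differentiability of the minimal average action as a function of the rotation number, \emph{Bol. Soc. Brasil. Mat.} 21 (1990).
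\bibitem{O} OpenAI, Continuous phase foliations create analytic caustic collars, preprint, github.com/openai/math, 2026.
\bibitem{Pom} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.
\bibitem{Po} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets, \emph{Comm. Pure Appl. Math.} 35 (1982).
\end{thebibliography}
\end{document}
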